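\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Spectra of periodic networks without planarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A periodic network is a connected $\Z^d$-periodic graph with positive conductances. Its spectrum is the cokernel of its Laplacian, together with the pairing induced by the Green function. For $d\le3$ we prove that two networks have the same spectrum if and only if they are related by finitely many star--mesh transformations, and we determine exactly which spectra occur. We assume neither planarity, minimality nor genericity. In every dimension we classify networks by the stable congruence class of the Laplacian. We also show that a real Laurent polynomial $P$ is the Laplacian determinant of a network if and only if it is positive on the unit torus apart from a nondegenerate zero at $(1,\dots,1)$, and all nonconstant Fourier coefficients of $-\log P$ are positive.
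\end{abstract}
\tableofcontents

\section{Introduction}

A \emph{periodic network} is a connected graph on which $\Z^d$ acts freely with finitely many orbits of vertices and edges, together with an invariant function $c$ from the edges to the positive reals. We merge parallel edges by adding their conductances, and discard loops. If there are $n$ orbits of vertices, the Laplacian is an $n\times n$ matrix $\Delta(z)$ over
$$R=\R[z_1^{\pm1},\dots,z_d^{\pm1}].$$
It is Hermitian for the involution $F^*(z)=F(z^{-1})^T$. Its determinant $P$ is the \emph{characteristic polynomial} of the network.

The basic local move on networks is the \emph{star--mesh transformation}. It deletes a vertex $v$ and joins each pair $u,w$ of its neighbors by an edge of conductance $c(u,v)c(v,w)/\sum_{v'}c(v,v')$. We apply it simultaneously at all vertices of an orbit, provided no two of them are adjacent. Removal of a pendant edge, the series law and the $Y$--$\Delta$ move are the cases of degree one, two and three. Two networks are \emph{equivalent} if, up to a global scaling of $c$, they are joined by finitely many star--mesh transformations and their inverses. All intermediate conductances must be positive. Let $\mathcal R_d$ be the set of equivalence classes.

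Spectral classifications of networks have relied on planarity. Networks in a disk are classified by their response matrices \cite{CGV,CIM}. On the torus, following the spectral theory of the dimer model \cite{KO,GK,Fock}, George \cite{George} showed that the space of minimal planar networks with a given Newton polygon and complex conductances is birational to a space of symmetric curves with Prym divisors. For positive conductances the curve is a Harnack curve \cite{K19}. The proofs use zig-zag paths and Temperley's bijection. These are lost when two edges cross, and they have no counterpart for $d=3$. Our aim is to classify all periodic networks.

Let $\K$ be the field of fractions of $R$. The \emph{spectrum} of a network is the isomorphism class of the pair
$$\cM=R^n/\Delta R^n,\qquad \lambda:\cM\times\cM\to\K/R,\quad \lambda(x,y)=x^*\Delta^{-1}y .$$
The module $\cM$ is a sheaf on the hypersurface $P=0$. It is the sheaf from which the divisor of \cite{George} is obtained, and it is the Laplacian module of \cite{SW}. The pairing is the Green function modulo finitely supported functions.

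Let $\T$ be the unit torus in $(\C^*)^d$ and let $\one=(1,\dots,1)$. We call $P\in R$ \emph{admissible} if
\begin{enumerate}
\item $P$ is positive on $\T\setminus\{\one\}$ and vanishes at $\one$ with nondegenerate Hessian;
\item the Fourier coefficient of $-\log P$ at every $\gamma\in\Z^d\setminus\{0\}$ is positive.
\end{enumerate}
For a network, this coefficient is the mass of the homology class $\gamma$ under the random walk loop measure \cite{LeJan}. Let $\mathcal S_d$ be the set of isomorphism classes of pairs $(\cM,\lambda)$ such that
\begin{enumerate}
\item[(S1)] $\cM$ is the cokernel of a square matrix over $R$ whose determinant $P$ is admissible;
\item[(S2)] $\lambda:\cM\times\cM\to\K/R$ is Hermitian and identifies $\cM$ with its module of antilinear maps to $\K/R$;
\item[(S3)] the fiber of $\cM$ at $\one$ is a line, and if $x\in\cM$ is nonzero in this fiber then $\lambda(x,x)=f/P$ with $f(\one)>0$.
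\end{enumerate}

\begin{theorem}\label{main}
For $d\le3$, the spectral map $\kappa:\mathcal R_d\to\mathcal S_d$ is a bijection.
\end{theorem}

When the hypersurface is smooth away from $\one$, this says that networks with characteristic polynomial $P$ correspond to real line bundles with a Prym type trivialization (Corollary \ref{prym}). The hypersurface need not be Harnack, and every such line bundle occurs.

We deduce Theorem \ref{main} from a classification that holds in every dimension. A Hermitian matrix over $R$ is \emph{admissible} if it is positive semidefinite on $\T$ and has admissible determinant. No condition is placed on the signs of its coefficients. Write $H\cong H'$ if $H'=U^*HU$ with $U$ invertible over $R$. Call $H$ and $H'$ \emph{stably congruent} if $H\oplus I_a\cong H'\oplus I_b$ for some $a,b$.

\begin{theorem}\label{alld}
For every $d\ge1$, taking the Laplacian is a bijection from $\mathcal R_d$ to the set of stable congruence classes of admissible matrices. In particular, $P\in R$ is the characteristic polynomial of a periodic network if and only if it is admissible.
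\end{theorem}

The main difficulty is to keep conductances positive. We first prove that the equivalence class is constant along a continuous family of congruent networks (Proposition \ref{path}). We then construct networks, and paths between them, in the larger class of networks of infinite range (Proposition \ref{infinite}). Truncating these produces small negative conductances, which we remove exactly by adding vertices (Lemma \ref{absorb}).

This plan is adapted from symbolic dynamics. The description of characteristic polynomials is a reversible, multivariable analogue of the theorem of Boyle and Handelman on the spectra of nonnegative matrices \cite{BH}. Proposition \ref{path} is modeled on the Path Theorem of Kim and Roush \cite{BKR}. Lemma \ref{root} is an analogue of a theorem of Laffey, Loewy and \v Smigoc \cite{LLS}. For integral group rings of finite groups, Boyle and Sullivan \cite{BS} reduced a positive equivalence relation to an algebraic one. The passage from matrices to spectra uses the theory of linking forms \cite{Ra81}. The algebraic results that we quote are stated in the Appendix.

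Our equivalence relation leaves the class of planar graphs, so the theorems above do not recover the theta function formulas of \cite{George}. The proofs give no bound on the number of moves.

\section{Resistor networks}

\subsection{Matrices on the torus}
Let $\cC$ be the ring of continuous functions on $\T$ with real Fourier coefficients, and $\cA$ the subring of real analytic ones, so $R\subset\cA\subset\cC$. Points of $\T$ are written $e^{ik}$ with $k\in[-\pi,\pi]^d$. For a matrix $F$, let $F_{ij,\gamma}$ be the coefficient of $z^\gamma$ in $F_{ij}$. We call $(i,j,\gamma)$ a \emph{position}, and an \emph{edge position} unless $i=j$ and $\gamma=0$. Put
$$|\gamma|=\sum_j|\gamma_j|,\qquad \|F\|_\rho=\sum_{i,j,\gamma}|F_{ij,\gamma}|e^{\rho|\gamma|},\qquad\|F\|=\|F\|_0 .$$
The \emph{degree} of a matrix over $R$ is the largest $|\gamma|$ that occurs in it. Inequalities between matrices, including elements of $\cA$, are coefficientwise unless we say ``on $\T$''. The words \emph{definite} and \emph{semidefinite} mean positive definite and positive semidefinite at every point of $\T$. The letters $c,C$ denote positive constants, $e_i$ is a unit vector, and $\one$ also denotes a column of ones.

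Families are indexed by $t\in[0,1]$. A family over $R$ is \emph{continuous} if it has bounded degree and continuous coefficients. A family over $\cA$ is continuous if it is continuous in $\|\cdot\|_\rho$ for some $\rho>0$. By the Cauchy estimates, continuity over $\cA$ is preserved by inverses of definite matrices and by logarithms and real powers of definite functions, at the cost of decreasing $\rho$. A \emph{continuous word} is a product of elementary matrices $E_{ij}(f_t)=I+f_te_ie_j^T$, $i\ne j$, with a fixed list of index pairs and continuous parameters $f_t$.

A Hermitian matrix over $\cA$ is \emph{critical} if it is semidefinite and its determinant vanishes on $\T$ only at $\one$, with nondegenerate Hessian. Its kernel at $\one$ is then a line. Indeed, by semidefiniteness the form is $O(|k|^2)$ on this kernel, so a larger kernel would make the determinant $O(|k|^4)$.

A \emph{Z-matrix} is a Hermitian matrix over $\cA$ whose coefficients at edge positions are nonpositive. A $1\times1$ Z-matrix is a \emph{Z-function}. A Z-matrix $F$ is \emph{connected} if the graph that joins $(i,\alpha)$ to $(j,\alpha+\gamma)$ whenever $F_{ij,\gamma}\ne0$ is connected. Suppose $M$ is a definite Z-matrix and $\mu>\|M\|$. Then $Q=I-M/\mu\ge0$, the coefficients $Q_{ii,0}$ are positive, and
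\begin{equation}\label{neumann}
M^{-1}=\mu^{-1}\sum_{l\ge0}Q^l\ge0 .
\end{equation}
If $M$ is connected, every coefficient of $M^{-1}$ is positive. By \eqref{neumann}, the Schur complement of a definite block in a Z-matrix is a Z-matrix. The binomial series shows that, for a definite Z-function $q$ and $0\le s\le1$,
\begin{equation}\label{binomial}
q^s\text{ is a Z-function},\qquad 0\le q^{-s}\le Cq^{-1}.
\end{equation}

\subsection{The Laplacian}
Choose representatives $v_1,\dots,v_n$ of the vertex orbits. Then
$$\Delta_{ij}=\delta_{ij}\sum_vc(v_i,v)-\sum_\gamma c(v_i,v_j+\gamma)z^\gamma .$$

\begin{lemma}\label{necessary}
The Laplacian of a network is admissible. Equivalent networks have stably congruent Laplacians.
\end{lemma}
\begin{proof}
For $z\in\T$, the number $f^*\Delta(z)f$ is the energy per period of the function $v_i+\gamma\mapsto z^\gamma f_i$. Following a path from $v_i$ to $v_i+e_j$ gives $|z_j-1|^2|f_i|^2\le Cf^*\Delta(z)f$. So all eigenvalues are at least $c|k|^2$. The kernel of $\Delta(\one)$ consists of the constants, and hence $\Delta$ is critical. With $Q=I-\Delta/\mu$ and $\mu>\|\Delta\|$,
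\begin{equation}\label{loops}
-\log\det\Delta=-n\log\mu+\sum_{l\ge1}\frac{\operatorname{tr}Q^l}{l}.
\end{equation}
The terms of the sum are nonnegative on $\T$, so it converges in $L^1$. Since $Q\ge0$ and the graph is connected, all Fourier coefficients of the sum are positive.

A star--mesh transformation is the Schur complement of a constant diagonal entry, and completing the square is a stable congruence. Scaling $c$ and changing the $v_i$ are congruences.
\end{proof}

A \emph{network matrix} is a connected critical Z-matrix $F$ over $R$. By the Perron--Frobenius theorem, $\ker F(\one)$ is spanned by a positive vector $\phi$. Then $\diag(\phi)F\diag(\phi)$ is the Laplacian of a network, whose class we denote by $[F]\in\mathcal R_d$. If a principal block of $F$ is constant and diagonal, \emph{eliminating} it, that is, taking its Schur complement, is a sequence of star--mesh transformations and preserves $[F]$.

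\section{Spectral data}

For any Hermitian matrix $H$ over $R$ with $\det H\ne0$, let $\kappa(H)$ be its cokernel with the pairing $x^*H^{-1}y$. This satisfies (S2). It is unchanged by congruence, and by adding a Hermitian summand that is invertible over $R$. If $H$ is admissible, the adjugate of $H(\one)$ is a positive multiple of $\phi\phi^T$, where $\phi$ spans the kernel. This gives (S3). By Lemma \ref{necessary}, the map $\kappa:\mathcal R_d\to\mathcal S_d$ is well defined. The module $\cM$ determines $P$ up to a positive constant, since $P$ generates its Fitting ideal.

We record two consequences of Theorem \ref{main}. Let $\sigma(z)=z^{-1}$.

\begin{corollary}\label{prym}
Let $d\le3$. Let $P$ be admissible, with $dP\ne0$ at every zero of $P$ in $(\C^*)^d$ other than $\one$, and let $X=\operatorname{Spec}R/(P)$. Classes of networks with characteristic polynomial $P$ are in bijection with isomorphism classes of pairs $(\mathcal L,\tau)$. Here $\mathcal L$ is a line bundle on the real scheme $X$, and $\tau:\sigma^*\mathcal L\otimes\mathcal L\to\mathcal O_X$ is a $\sigma$-symmetric isomorphism that is positive on the fiber at $\one$.
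\end{corollary}
\begin{proof}
A square matrix has corank one at a smooth zero of its determinant. Together with (S3), this shows that $\cM$ is locally cyclic with Fitting ideal $(P)$, so it is a line bundle on $X$. Conversely, if $\mathcal L$ is a line bundle on $X$, the kernel of a surjection $R^n\to\mathcal L$ is projective, hence free (Theorem \ref{suslin}). So (S1) holds. Conditions (S2) and (S3) are the stated conditions on $\tau=P\lambda$.
\end{proof}

For $d=2$, this is the affine counterpart of the condition $S+\sigma(S)-q_1-q_2\equiv K$ of \cite{George}. The points at infinity do not appear, because sequences of $Y$--$\Delta$ moves already translate $S$ by divisors supported there.

Some transformations of networks, such as the electrical $R$-matrix \cite{LP}, are constructed by passing through negative conductances. A star--mesh transformation with real conductances and nonzero denominator still preserves $\kappa$, which gives the following.

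\begin{corollary}
Let $d\le3$. If two networks are joined by star--mesh transformations and their inverses through real conductances of arbitrary sign, then they are so joined through positive conductances.
\end{corollary}

\section{Deformations from star--mesh moves}

All matrices in this section are over $R$. Given a partition of the indices into nonempty sets $\sC$ and $\sS$, and a $\sC\times\sS$ matrix $T$, write
$$F=\begin{pmatrix}M&-u\\-u^*&N\end{pmatrix},\qquad
F[T]=\begin{pmatrix}I&T\\0&I\end{pmatrix}^{*}F\begin{pmatrix}I&T\\0&I\end{pmatrix}.$$
Passing to $F[T]$ keeps $M$ and replaces $u$ by $u-MT$.

\subsection{Slides}

\begin{lemma}\label{slide}
Let $F$ be a network matrix, $\mu>\|M\|$ and $0\le\mu T\le u$. Then $F[T]$ is a network matrix, and it has the same class as $F$.
\end{lemma}
\begin{proof}
We can write $\mu I-M=D^*D$, where $D\ge0$ has no zero row or column. To do so, take a row $\sqrt c\,(e_i+z^\gamma e_j)^T$ for each orbit of edges of $M$, where $c=-M_{ij,\gamma}$, and a positive multiple of $e_i^T$ for each $i$. Put $u'=u-\mu T$ and consider the Z-matrices
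$$\begin{pmatrix}\mu I&-D^*&-u\\-D&I&0\\-u^*&0&N\end{pmatrix},\qquad
\begin{pmatrix}\mu I&-D^*&-u'\\-D&I&-DT\\-u'^*&-T^*D^*&N-\mu^{-1}(u^*u-u'^*u')\end{pmatrix}.$$
Eliminating the second block gives $F$ and $F[T]$ respectively. Eliminating the first block gives the same matrix in both cases. No eliminated vertex is isolated, so all these matrices are network matrices.
\end{proof}

\subsection{Cores}
We now assign a class to certain matrices that have coefficients of the wrong sign.

\begin{definition}
The set $\sC$ is a \emph{core} of a critical matrix $F$ if $M$ is a connected definite Z-matrix, $u\ge0$ has no zero column, and $N-u^*M^{-1}u$ is strictly negative at every edge position.
\end{definition}

Given the first two conditions, every coefficient of $u^*M^{-1}u$ is positive. So the last condition needs to be checked only at the finitely many edge positions where $N$ is positive.

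Let $\sC$ be a core. A sequence $0=T_0,T_1,\dots$ is \emph{legal} if $0\le\mu(T_{l+1}-T_l)\le u-MT_l$ for all $l$ and some $\mu>\|F\|$. With $Q=I-M/\mu$, this reads
$$T_l\le T_{l+1}\le\mu^{-1}u+QT_l .$$
The \emph{standard sequence} is $T_l=\mu^{-1}\sum_{j<l}Q^ju$. For it, the blocks of $F[T_l]$ are
\begin{equation}\label{advance}
u_l=Q^lu,\qquad N_l=N-\mu^{-1}\sum_{j<2l}u^*Q^ju .
\end{equation}
The matrices $N_l$ decrease to $N-u^*M^{-1}u$, so $F[T_l]$ is a network matrix for large $l$. Moreover, for large $l$, $u_l$ is positive on any given finite set of positions and $N_l$ is negative on any given finite set of edge positions. By compactness, one $l$ serves for a whole continuous family with core $\sC$.

\begin{lemma}\label{core}
All network matrices $F[T_l]$ obtained from legal sequences have the same class, which we denote by $[F,\sC]$. If $\sC'\subset\sC$ are both cores, then $[F,\sC']=[F,\sC]$. If $F$ is a network matrix, then $[F,\sC]=[F]$.
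\end{lemma}
\begin{proof}
We argue as for the abelian property of sandpiles \cite{Dhar}. Take two legal sequences ending at $T_a$ and $T'_b$. Both are legal for the smaller of their two values of $\mu$. Let $\vee$ denote the coefficientwise maximum. Since $Q\ge0$ and $T_a\le\mu^{-1}u+QT_a$, the sequence $T_a\vee T'_l$, $0\le l\le b$, is a legal continuation of the first sequence. If $F[T_a]$ is a network matrix, it therefore has the class of $F[T_a\vee T'_b]$, by Lemma \ref{slide}. The same holds for $F[T'_b]$. This proves the first assertion, and the third follows by taking $l=0$.

For the second, take the standard sequence for $\sC'$ and replace its columns in $\sC\setminus\sC'$ by zero. The result is legal for $\sC'$. Extended by zero rows, it is also legal for $\sC$. For large $l$ it produces a network matrix: the $\sS\times\sS$ block is the same as for the standard sequence, and the rows in $\sC$ keep their signs.
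\end{proof}

\begin{lemma}\label{column}
Let $j\notin\sC$, let $f$ be a column with $f_j=0$, and put $X_s=I+sfe_j^T$ and $F_s=X_s^*FX_s$. Suppose that for every $s\in[0,1]$ the set $\sC$ is a core of $F_s$, and that $(F_s)_{ij,\gamma}<0$ whenever $i\in\sC$ and $f_{i,\gamma}\ne0$. Then $[F_0,\sC]=[F_1,\sC]$.
\end{lemma}
\begin{proof}
Let $W_s=\left(\begin{smallmatrix}I&T_l(s)\\0&I\end{smallmatrix}\right)$ come from the standard sequence of $F_s$, with a common $\mu$ and a common large $l$. Put $\tilde F_s=W_s^*F_sW_s$. Only column $j$ of $u$ depends on $s$, and it changes by $s(uf_{\sS}-Mf_{\sC})$. It follows that
$$X_sW_s=W_0(I+s\tilde fe_j^T),\qquad \tilde f_{\sS}=f_{\sS},\quad\tilde f_{\sC}=Q^lf_{\sC}.$$
Column $j$ of the network matrix $\tilde F_s$ is strictly negative on the support of $\tilde f$. In the rows of $\sC$ this follows from the hypothesis and \eqref{advance}. In the rows of $\sS$ it holds because $l$ is large.

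Split $\tilde f=f^+-f^-$ into its positive and negative parts. Use the partition whose second part is $\{j\}$. Then $\tilde F_s[\delta f^+]=\tilde F_{s+\delta}[\delta f^-]$, and Lemma \ref{slide} applies to both sides for small $\delta>0$, uniformly in $s$. Hence $[\tilde F_s]$ is constant.
\end{proof}

\subsection{Auxiliary vertices}
Let $H$ be a critical $n\times n$ matrix. Choose an invertible constant $n\times n$ matrix $A\ge0$, a constant $r\times n$ matrix $B\ge0$, and an arbitrary $r\times n$ matrix $Y$. Put $K=YA^{-1}$,
$$X=\begin{pmatrix}I&0&0\\-A&I&-K^*\\-B-Y&0&I\end{pmatrix},$$
and
\begin{equation}\label{Phi}
\Phi(H,Y)=X^*(H\oplus I)X=
\begin{pmatrix}H+A^TA+(B+Y)^*(B+Y)&-A^T&-B^T\\-A&I&-K^*\\-B&-K&I+KK^*\end{pmatrix}.
\end{equation}
We call the three sets of indices $x,y,w$. The term $Y$ lets us add conductances to the $x$ block without changing its coupling to $y$ and $w$. Eliminating $y$ and $w$ from $\Phi(H,0)$ gives $H$.

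Call a Z-matrix \emph{thick} if it is strictly negative at every edge position with $|\gamma|\le1$.

\begin{lemma}\label{local}
Let $\Delta$ be a thick network matrix of size $n\ge2$, and let $L\ge2$. There is $\delta>0$ with the following property. Suppose $H_0,\dots,H_m$ have degree at most $L$ and satisfy $\|H_l-\Delta\|<\delta$. Suppose each is obtained from the previous one by congruence by some $E_{ij}(f)$ with $\deg f\le L$ and $\|f\|<\delta$. If $H_0$ and $H_m$ are network matrices, then $[H_0]=[H_m]$.
\end{lemma}
\begin{proof}
Index $w$ by the $\gamma$ with $2\le|\gamma|\le L$. Let $A=\eta(I+\one\one^T)$, and let every entry of $B$ be $\eta$. Fix $\eta>0$ so small that the $x$ block of $\Phi(\Delta,0)$ is a thick Z-matrix. Then every nonempty $\sC\subset x$ is a core of $\Phi(\Delta,0)$. By continuity:
\begin{itemize}
\item[$(*)$] $\sC$ is a core of any critical matrix of bounded degree that is close enough to $\Phi(\Delta,0)$ and is nonpositive at the edge positions in the rows of $\sC$.
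\end{itemize}
Let $Y_\theta$ have row $\gamma$ equal to $-\theta z^\gamma\one^T$. Take $\theta>0$ small and then $\delta$ much smaller. All matrices below then have bounded degree and are close enough to $\Phi(\Delta,0)$ for $(*)$.

Suppose $Y$ is obtained from $Y_\theta$ by replacing some entries by zero. Then $Y^*Y$ is constant, so $(B+Y)^*(B+Y)$ has degree at most $L$ and is nonpositive at all $\gamma\ne0$. For $Y=Y_\theta$ it equals $-2\eta\theta$ at every position with $2\le|\gamma|\le L$. So the $x$ block of $\Phi(H_l,Y_\theta)$ is a Z-matrix, strictly negative at all edge positions with $|\gamma|\le L$. The lemma follows from two claims.

\emph{Claim 1: $[\Phi(H_l,Y_\theta),x]$ does not depend on $l$.} Passing from $H_l$ to $H_{l+1}$ amounts to replacing $X$ by $(E_{ij}(f)\oplus I)X$. This changes only column $x_j$ of $X$. It adds to it $f$ times column $x_i$ and a combination of the columns $y,w$. Scale this change by $s\in[0,1]$ and take $\sC=x\setminus\{x_j\}$. The rows in $\sC$ are affine in $s$, and they have the signs required by $(*)$ and Lemma \ref{column} at both ends. Lemmas \ref{column} and \ref{core} give the claim.

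\emph{Claim 2: if $H=H_l$ is a network matrix, then $[\Phi(H,Y_\theta),x]=[H]$.} Replace the entries of $Y_\theta$ by zero one at a time. Since $H$ is a Z-matrix, $x$ is a core of every $\Phi(H,Y)$ that occurs. Adding $g$ to the entry $(\gamma,i)$ of $Y$ changes two columns of $X$, which we treat in turn with $\sC=x\setminus\{x_i\}$.

First, column $x_i$ changes by a combination of the columns $y,w$. In the rows of $\sC$ only column $x_i$ of $\Phi$ is affected, and it moves affinely between two nonpositive values. Second, column $w_\gamma$ changes by the combination $-g^*(A^T)^{-1}e_i$ of the columns $y$. The $(x,y)$ block is $-A^T$ in the rows of $\sC$, so these rows do not change. Thus $(*)$ and Lemma \ref{column} apply to both steps. By Lemma \ref{core}, the class is $[\Phi(H,0),x]=[H]$.
\end{proof}

\subsection{Continuous families}

\begin{proposition}\label{path}
Let $U_t$ be a continuous word over $R$ of size at least $3$. If $\sC$ is a core of $F_t=U_t^*FU_t$ for all $t$, then $[F_0,\sC]=[F_1,\sC]$.
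\end{proposition}
\begin{proof}
Apply the standard sequence until $F_t$ is a network matrix, $N$ is thick, and $u$ is positive at all positions with $|\gamma|\le1$. Then apply Lemma \ref{slide} with $\sC$ and $\sS$ exchanged and $T=u^*/\mu'$, where $\mu'$ is large. By \eqref{advance} with $l=1$, the result is thick. These operations are congruences by continuous words. So we may assume that every $F_t$ is a thick network matrix, and we must show that $[F_t]$ is locally constant.

Fix $t$. By Lemma \ref{local}, it suffices to write $U_t^{-1}U_s$ as a product of a bounded number of elementary matrices of bounded degree whose parameters tend to zero as $s\to t$. It is a product of conjugates of such matrices by fixed words. So it suffices to conjugate a small $E_{ij}(f)$ by one fixed $E_{ab}(g)$. If $(a,b)\ne(j,i)$, the result is a product of at most two small elementary matrices. If $(a,b)=(j,i)$, we reduce to that case by choosing $h\ne i,j$ and writing
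$$E_{ij}(f)=[E_{ih}(f/\epsilon),E_{hj}(\epsilon)],\qquad\epsilon=\|f\|^{1/2}.\qedhere$$
\end{proof}

\section{Networks of infinite range}

We now work with Z-matrices over $\cA$, which describe networks with exponentially decaying conductances.

\subsection{Random walk estimates}

\begin{lemma}\label{green}
Let $\Theta_t$ be a continuous family of connected critical Z-matrices, let $\rho>0$, and let $\mu>2\max\|\Theta_t\|$. There are $\delta,c,C>0$ with the following property. Let $M$ be a Z-matrix with $\|M-\Theta_t\|<\delta$ for some $t$, and put $Q=I-M/\mu$. Then $Q\ge0$, and for each position $(i,j,\gamma)$ there is $l$ with
$$1\le l\le C(1+|\gamma|),\qquad (Q^l)_{ij,\gamma}\ge ce^{-\rho|\gamma|/2}.$$
\end{lemma}
\begin{proof}
By compactness it suffices to treat one $\Theta$. Let $Q_0=I-\Theta/\mu$ and $q_l=(Q_0^l)_{11}$. By criticality, $0\le q_l\le e^{-cl|k|^2}$ on $\T$. The kernel of $\Theta(\one)$ contains a positive vector, so $q_l(\one)\ge c$. Also $q_l$ has Lipschitz constant $O(l)$, so its integral is at least $cl^{-d}$.

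Let $|\gamma|=m$ and $l=m^3$. Splitting the integral of $q_l\cos(k\cdot\gamma)$ at $|k|=1/m$ gives $(q_l)_\gamma\ge cm^{-3d}-Ce^{-cm}$. Fix $m$ so large that this exceeds $e^{-\rho m/2}$. The resulting strict inequalities for $\gamma=\pm me_1,\dots,\pm me_d$ persist when $Q_0$ is replaced by a nearby $Q$.

Write a general $\gamma$ as $m\alpha+\beta$, with $m|\alpha|\le|\gamma|$ and $|\beta|\le dm$. By connectivity there is a fixed $l_0$ such that $Q^{l_0}$ is at least $c$ at all positions $(i,1,0)$ and $(1,j,\beta)$. Now take $l=2l_0+m^3|\alpha|$.
\end{proof}

The next estimate is Cram\'er's saddle point argument, applied to a walk whose steps may have negative weights.

\begin{lemma}\label{cramer}
Let $P\in R$ be critical, $\mu>2\|P\|$ and $Q=1-P/\mu$. There are $b,s,c,C>0$ such that, for all large $l$,
$$(Q^l)_\gamma\ge cl^{-d/2}e^{-C|\gamma|^2/l}\quad\text{if }|\gamma|\le bl,\qquad
|(Q^l)_\gamma|\le e^{-s|\gamma|}\quad\text{if }|\gamma|\ge bl .$$
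The estimates are locally uniform in $P$ of bounded degree.
\end{lemma}
\begin{proof}
The function $\varphi(\xi)=\log Q(e^\xi)$ is even and analytic near $0$, vanishes at $0$, and has positive definite Hessian. For small real $\xi$ we have $|Q(e^{\xi+ik})|\le e^{\varphi(\xi)-c|k|^2}$. This follows from Taylor's formula for small $k$, and from continuity for the other $k$. Shifting the contour,
$$(Q^l)_\gamma=e^{l\varphi(\xi)-\xi\cdot\gamma}\int\left(\frac{Q(e^{\xi+ik})}{Q(e^\xi)}\right)^le^{-ik\cdot\gamma}\frac{dk}{(2\pi)^d}.$$
If $|\gamma|\le bl$ with $b$ small, choose $\xi=O(|\gamma|/l)$ with $\nabla\varphi(\xi)=\gamma/l$. The prefactor is at least $e^{-C|\gamma|^2/l}$. Rescale $k$ by $\sqrt l$. Dominated convergence shows that the integral is $(1+o(1))(2\pi l)^{-d/2}(\det\varphi''(\xi))^{-1/2}$, uniformly in $\xi$.

If $|\gamma|\ge bl$, take $\xi_j=2s\operatorname{sign}\gamma_j$. For small $s$ we have $l\varphi(\xi)\le Cs^2|\gamma|/b\le s|\gamma|$, which gives the second bound.
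\end{proof}

\subsection{Factoring the characteristic polynomial}

\begin{lemma}\label{multiple}
If $P\in R$ is critical, then $P=ap$, where $a$ is a Z-function and $p\in\cA$ is definite.
\end{lemma}
\begin{proof}
With $Q$ as in Lemma \ref{cramer} and $0<\beta<1$, put
$$a=1-(1-\beta)\sum_{l\ge m}\beta^{l-m}Q^l=P\cdot\frac{\beta+(1-\beta)(1+Q+\dots+Q^{m-1})}{\mu(1-\beta Q)} .$$
The last factor is definite. We choose $\beta$ and $m$ so that every coefficient of the infinite sum is positive. If $m$ is large and $|\gamma|\le bm$, every term is positive at $\gamma$. Suppose $|\gamma|>bm$. The terms with $l<|\gamma|/b$ contribute at most $b^{-1}|\gamma|e^{-s|\gamma|}$ in absolute value, and the others are positive. For an integer $\Lambda\ge1/b$, the term $l=\Lambda|\gamma|$ is at least
$$c(\Lambda|\gamma|)^{-d/2}\bigl(\beta^\Lambda e^{-C/\Lambda}\bigr)^{|\gamma|}.$$
Choose $\Lambda$ and then $\beta$ so that $\beta^\Lambda e^{-C/\Lambda}>e^{-s/2}$, and finally take $m$ large.
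\end{proof}

A critical Z-function is connected, since otherwise it would vanish at a nontrivial character. The next lemma is where the positivity of the coefficients of $-\log P$ is used.

\begin{lemma}\label{root}
Let $P=a_tp_t$ be admissible, where $a_t$ is a continuous family of Z-functions and $p_t$ is a continuous family of definite elements of $\cA$. There is $\epsilon>0$ such that, for every large integer $N$,
$$h_t=(P+\epsilon p_t)^{1/N}$$
is a Z-function for all $t$. Moreover $h_t^{-1}\le CG_t$, where $G_t=(a_t+\epsilon)^{-1}$.
\end{lemma}
\begin{proof}
All estimates are uniform in $t$, which we omit. Choose $\rho$ so that $\log p$ is continuous in $\|\cdot\|_\rho$. Let $Q=1-(a+\epsilon)/\mu$ with $\mu$ large. Lemma \ref{green} applies to $Q$, with constants independent of small $\epsilon$.

Suppose $E=\sum_{l\ge l_0}b_lQ^l$ with $0\le b_l\le(1+m)^2b_{l+m}$ for all $l\ge l_0$ and $m\ge0$. Then $Q^mE\le(1+m)^2E$. Lemma \ref{green} gives $E_{\gamma-\alpha}\le C(1+|\alpha|)^2e^{\rho|\alpha|/2}E_\gamma$, and therefore
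\begin{equation}\label{harnack}
|(fE)_\gamma|\le C\|f\|_\rho E_\gamma .
\end{equation}

For $0<\theta\le\frac12$ write $(1-Q)^\theta=1-\theta E$ and $p^\theta=1+\theta r$. Then $E=\sum_{l\ge1}b_lQ^l$, where $b_1=1$ and
$$\frac{b_{l+1}}{b_l}=\frac{l-\theta}{l+1}\ge\frac{l^2}{(l+1)^2}.$$
So \eqref{harnack} holds for $E$. Also $b_l\ge l^{-2}$, so $E_\gamma\ge c(1+|\gamma|)^{-2}e^{-\rho|\gamma|/2}$. The norm $\|r\|_\rho$ is bounded. We have
$$(P+\epsilon p)^\theta=\mu^\theta(1-\theta J),\qquad J=E-r+\theta rE .$$
These estimates give a radius $L$ such that $J_\gamma>0$ for $|\gamma|>L$ and all small $\epsilon$ and $\theta$.

Now let $0<|\gamma|\le L$. As $\theta\to0$, the coefficient $J_\gamma$ tends to that of $-\log(P+\epsilon p)$. As $\epsilon\to0$, this function tends to $-\log P$ in $L^1$. By admissibility, $J_\gamma>0$ if we choose first $\epsilon$ and then $\theta=1/N$ small. So $h$ is a Z-function.

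Finally, $h^{-1}\ge0$ has positive constant term, so $h^{-1}\le Ch^{-N}=Cp^{-1}G$. Apply \eqref{harnack} to $G=\mu^{-1}\sum_{l\ge0}Q^l$.
\end{proof}

\subsection{Existence and connectedness}

\begin{proposition}\label{infinite}
Let $P$ be admissible.
\begin{enumerate}
\item For every large $m$ there is an $m\times m$ connected critical Z-matrix with determinant $P$.
\item Let $\Delta,\Delta'$ be $n\times n$ Laplacians with determinant $P$. For every large $m$ there is a continuous family $\Theta_t$ of such matrices in which $\Theta_0\cong\Delta\oplus I$ and $\Theta_1\cong\Delta'\oplus I$ are network matrices, with $[\Theta_0]=[\Delta]$ and $[\Theta_1]=[\Delta']$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the setting of Lemma \ref{root}, let $M$ be a definite Z-matrix with
\begin{equation}\label{dominated}
\det M=P+\epsilon p_t,\qquad M^{-1}\le CG_t\one\one^T .
\end{equation}
For a constant column $u\ge0$ put
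$$\Theta(M,u)=\begin{pmatrix}M&-u\\-u^T&1-\epsilon G_t+u^TM^{-1}u\end{pmatrix}.$$
The Schur complement of $M$ is $a_t/(a_t+\epsilon)$, so this matrix is critical with determinant $P$. If $\eta>0$ is small and $u\le\eta\one$, the corner entry is negative at every $\gamma\ne0$. So $\Theta(M,u)$ is a Z-matrix, and it is connected when $u=\eta\one$. Part 1 follows from Lemma \ref{multiple} with $M=hI_N$.

For part 2, let $p$ be the leading principal minor of $\Delta$ of size $n-1$. It is definite, and $a=P/p$ is a Schur complement, hence a Z-function. Define $p',a'$ in the same way from $\Delta'$. Apply Lemma \ref{root} to $a_t=(1-t)a+ta'$, for which $1/p_t=(1-t)/p+t/p'$.

Let $M_0=\Delta+\epsilon e_ne_n^T$ and $M_1=\Delta'+\epsilon e_ne_n^T$. Then $\det M_0=P+\epsilon p_0$ and $(M_0^{-1})_{nn}=G_0$. In the notation of \eqref{neumann}, $Q^lM_0^{-1}Q^l\le M_0^{-1}$, and for large $l$ every entry of $Q^l$ has positive constant term. So $M_0$ satisfies \eqref{dominated}. We join $M_0\oplus I_N$ to $M_1\oplus I_N$ through definite Z-matrices that satisfy \eqref{dominated} with one constant $C$.

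First we make $M_0$ diagonal. Write it as the value at $s=1$ of
$$\begin{pmatrix}q&-sv\\-sv^*&S+s^2v^*v/q\end{pmatrix},\quad\text{whose inverse is}\quad
\begin{pmatrix}q^{-1}+s^2vS^{-1}v^*/q^2&svS^{-1}/q\\sS^{-1}v^*/q&S^{-1}\end{pmatrix},$$
with $q$ a scalar. As $s$ decreases to $0$, the matrix remains a Z-matrix, its determinant is constant, and its inverse decreases. Repeating this with $S$, we reach $\diag(q_1,\dots,q_n)$, where $\prod q_i=h_0^N$.

Next follow $\diag(q_1^{1-s},\dots,q_n^{1-s})\oplus h_0^sI_N$ from $s=0$ to $s=1$. This is allowed by \eqref{binomial} and Lemma \ref{root}. Then follow $I_n\oplus h_tI_N$ from $t=0$ to $t=1$. Finally, run the corresponding steps for $M_1$ backwards.

Applying $\Theta(\cdot,\eta\one)$ with $\eta$ small gives a path of connected critical Z-matrices. At each end, keep $M$ fixed and move $u$ linearly to $(\eta e_n,\eta\one)$, and then to $(\sqrt\epsilon\,e_n,\eta\one)$. For $u=(se_n,\eta\one)$ the corner entry is $1+N\eta^2-(\epsilon-s^2)G_t$, so we stay among connected Z-matrices. The two final matrices are over $R$. Eliminating the block $I_N$ and then the last index gives $\Delta$ and $\Delta'$.
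\end{proof}

\section{Inverse spectral map}

Two lemmas take us from infinite range back to finite range.

\begin{lemma}\label{lift}
Let $H_t$ over $R$ and $\Theta_t$ over $\cA$ be continuous families of critical $m\times m$ matrices with determinant $P$. Suppose that the kernel vectors of $H_t(\one)$ and $\Theta_t(\one)$ have nonzero last coordinate. Then there is $\rho>0$ such that $\Theta_t$ is continuous in $\|\cdot\|_\rho$ and the following holds. For every $\delta>0$ there is a continuous word $V_t$ over $R$ with $\|V_t^*H_tV_t-\Theta_t\|_\rho<\delta$, and with $V_t=I$ whenever $H_t=\Theta_t$.
\end{lemma}
\begin{proof}
The leading blocks of size $m-1$ are definite. By Cholesky factorization, each of the two matrices is uniquely of the form $W^*\diag(1,\dots,1,P)W$, where $W$ is upper triangular over $\cA$ with definite diagonal entries. The factors are continuous in $t$. Hence $\Theta_t=\hat V_t^*H_t\hat V_t$, where $\hat V_t$ is continuous and upper triangular, has determinant $1$, and equals $I$ when $H_t=\Theta_t$.

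The family $\hat V_t$ is a continuous word over $\cA$. For the diagonal part, use $\diag(f,f^{-1})=w(f)w(-1)$ with $w(f)=E_{12}(f)E_{21}(-f^{-1})E_{12}(f)$. All parameters are constants when $\hat V_t=I$. Choose $\rho$ so that the parameters and $\Theta_t$ are continuous in $\|\cdot\|_\rho$. Truncate the Fourier series of the parameters at a high degree. By compactness, the error tends to zero uniformly in $t$.
\end{proof}

\begin{lemma}\label{absorb}
Let $\Theta_t$ be a family of connected critical Z-matrices that is continuous in $\|\cdot\|_\rho$, $\rho>0$. There is $\delta>0$ with the following property. Let $H_t$ be a continuous family of critical matrices over $R$ with $\|H_t-\Theta_t\|_\rho<\delta$. Then there are $A,B$ and a continuous family $Y_t$ such that $x$ is a core of $\Phi(H_t,Y_t)$ for all $t$. Moreover $[\Phi(H_t,Y_t),x]=[H_t]$ whenever $H_t$ is a network matrix.
\end{lemma}

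It is essential here that $\delta$ does not depend on the degree of $H_t$.

\begin{proof}
Let $\eta>0$ be small, and put $\delta=\eta^5$, $A=\eta I$ and $\eta_\gamma=\eta e^{-\rho|\gamma|/4}$. Index $w$ by the edge positions $\pi=(i,j,\gamma)$ with $|\gamma|\le\max_t\deg H_t$. Let row $\pi$ of $B$ be $\eta_\gamma e_i^T$, and let row $\pi$ of $Y_t$ be $-\theta_\pi z^\gamma e_j^T$, where
$$\theta_\pi=\max\{(H_t)_{ij,\gamma},0\}/\eta_\gamma .$$
Since $\Theta_t$ is a Z-matrix,
\begin{equation}\label{theta}
\theta_\pi\le\delta e^{-\rho|\gamma|}/\eta_\gamma=\eta^3\eta_\gamma e^{-\rho|\gamma|/2}.
\end{equation}

Let $M$ be the $x$ block of \eqref{Phi}. It is definite. At an edge position its coefficient is $(H_t)_{ij,\gamma}-2\eta_\gamma\theta_\pi=-|(H_t)_{ij,\gamma}|$, so it is a Z-matrix. Also
$$\|M-\Theta_t\|\le\delta+\|A^TA\|+\sum_\pi(\eta_\gamma+\theta_\pi)^2\le C\eta^2 .$$
By Lemma \ref{green} and \eqref{neumann}, for small $\eta$ the matrix $M$ is connected and $(M^{-1})_{ij,\alpha}\ge ce^{-\rho|\alpha|/2}$ at all positions. Here $c$ and $C$ depend only on $\rho$ and the family $\Theta_t$.

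It remains to check the Schur complement, with $u=(A^T,B^T)$. By \eqref{theta}, row $\pi$ of $K$ has at most one nonzero coefficient. It has exponent $\gamma$ and size at most $\eta^2\eta_\gamma e^{-\rho|\gamma|/2}$. The corresponding coefficient of $u^*M^{-1}u$ is at least $c\eta\eta_\gamma e^{-\rho|\gamma|/2}$. The entry $(\pi,\pi')$ of $KK^*$ is a multiple of $z^{\gamma-\gamma'}$ of size at most $\eta^4\eta_\gamma\eta_{\gamma'}e^{-\rho|\gamma-\gamma'|/2}$. The corresponding coefficient of $u^*M^{-1}u$ is at least $c\eta_\gamma\eta_{\gamma'}e^{-\rho|\gamma-\gamma'|/2}$. So $x$ is a core once $\eta<\min(c,1)$.

If $H_t$ is a network matrix, then $Y_t=0$, and $\Phi(H_t,0)$ is a network matrix of class $[H_t]$.
\end{proof}

\begin{theorem}\label{onto}
Every admissible matrix $H$ is stably congruent to the Laplacian of a network.
\end{theorem}
\begin{proof}
Take $\Theta$ from Proposition \ref{infinite}(1), with determinant $\det H$ and of size at least that of $H$. Its kernel vector is positive. Replace $H$ by $H\oplus I$ of the same size, and make a constant change of basis of determinant $1$ so that its kernel vector has nonzero last coordinate. Lemmas \ref{lift} and \ref{absorb}, applied to constant families, give a matrix that is stably congruent to $H$ and has a core. The standard sequence turns it into a network matrix.
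\end{proof}

\section{Completeness of star--mesh transformations}

\begin{theorem}\label{into}
Networks with stably congruent Laplacians are equivalent.
\end{theorem}
\begin{proof}
After attaching pendant edges and scaling, the Laplacians $\Delta,\Delta'$ have the same size and the same determinant. Take $\Theta_t$ from Proposition \ref{infinite}(2), with $m\ge3$ so large that $\Theta_1=U^*\Theta_0U$ for some $U\in GL_m(R)$. Then $\det U=\pm z^\gamma$.

Let $\phi_0$ be a positive kernel vector of $\Theta_0(\one)$. Replacing $U$ by $-U$ if necessary, we may assume that $\phi_1=U(\one)^{-1}\phi_0$ is positive. Composing $U$ with an automorphism of the summand $I$ in $\Theta_0\cong\Delta\oplus I$, we may also assume that $\det U=1$. By Theorem \ref{suslin}, $U$ is a product of elementary matrices. Multiplying their parameters by $t$ gives a continuous word $W_t$ from $I$ to $U$.

The kernel of $W_t^*\Theta_0W_t$ at $\one$ is spanned by $\phi_t=W_t(\one)^{-1}\phi_0$. The group $SL_m(\R)$ acts transitively on $\R^m\setminus\{0\}$ with connected stabilizers. So there is a path $g_t$ in $SL_m(\R)$ with $g_0=g_1=I$ and $g_t((1-t)\phi_0+t\phi_1)=\phi_t$. It is a product of finitely many paths near $I$, hence a continuous word by Gaussian elimination. After replacing $W_t$ by $W_tg_t$, all the kernel vectors are positive.

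Apply Lemma \ref{lift} to $W_t^*\Theta_0W_t$ and $\Theta_t$, with the $\delta$ of Lemma \ref{absorb}. We obtain
$$H_t=(W_tV_t)^*\Theta_0(W_tV_t),\qquad H_0=\Theta_0,\quad H_1=\Theta_1,$$
such that $x$ is a core of $F_t=\Phi(H_t,Y_t)$ for all $t$. By \eqref{Phi}, $F_t$ is congruent to $\Theta_0\oplus I$ by a continuous word. Proposition \ref{path} gives
$$[\Delta]=[\Theta_0]=[F_0,x]=[F_1,x]=[\Theta_1]=[\Delta'].\qedhere$$
\end{proof}

Lemma \ref{necessary} and Theorems \ref{onto} and \ref{into} prove Theorem \ref{alld}. Its last assertion comes from the $1\times1$ matrix $H=(P)$. The infinitely many inequalities in the definition of admissibility reduce locally to finitely many:

\begin{corollary}
Among the $P\in R$ of bounded degree with $P=P^*$ and $P(\one)=0$, the characteristic polynomials of networks form an open set.
\end{corollary}
\begin{proof}
Criticality is an open condition. Expand $-\log P$ as in \eqref{loops}, with $n=1$. For large $|\gamma|$, Lemma \ref{cramer} shows that the negative terms at $\gamma$ have exponentially small sum, while the term $l=|\gamma|^2$ is at least $c|\gamma|^{-d-2}$. So the coefficient is positive outside a finite set, locally uniformly in $P$. The remaining coefficients are continuous in $P$.
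\end{proof}

For example, for small $t>0$ the polynomial
$$4-z-z^{-1}-w-w^{-1}-t(2-z^3-z^{-3})$$
comes from a network with positive conductances. No such network is planar: in the planar case, the expansion of $\det\Delta$ in cycle rooted spanning forests \cite{K11} forces a negative coefficient at the vertex $(3,0)$ of the Newton polygon.

\section{From spectra to matrices}

In this section $d\le3$. We show that $\kappa$ is a bijection from stable congruence classes of admissible matrices to $\mathcal S_d$. Together with Theorem \ref{alld}, this proves Theorem \ref{main}.

For a Hermitian matrix $F$ over $R$ write $\langle x,y\rangle=x^*Fy$. A \emph{frame} is a matrix $e$ over $R$ with $\langle e,e\rangle=-I$. Its span splits off orthogonally, and the complement is free by Theorem \ref{suslin}. Suppose $f$ is a matrix over $R$ and $-I-\langle f,f\rangle$ is definite. By Theorem \ref{dritschel} it equals $B^*B$. Appending the rows of $B$ to $f$ then \emph{completes} $f$ to a frame of $F\oplus I$.

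\subsection{Injectivity}

\begin{lemma}\label{cancel}
Let $H,H'$ be semidefinite matrices over $R$. If $H\oplus-I_k\cong H'\oplus-I_k$, then $H$ and $H'$ are stably congruent.
\end{lemma}
\begin{proof}
The form $F=H\oplus-I_k$ has two frames $e=\binom0I$ and $e'=\binom xA$, with complements $H$ and $H'$. Call two frames \emph{related} if an isometry of some $F\oplus I$ carries one to the other. It suffices to show that $e$ and $e'$ are related. We use two criteria for frames $f,f'$.

(a) \emph{If $\langle f,f'\rangle=-sI$ for a real number $s>1$, they are related.} With $v=f-f'$, the reflection $y\mapsto y-v\langle v,y\rangle/(s-1)$ carries $f$ to $f'$.

(b) \emph{They are related if $\langle f,f'\rangle$ is uniformly close enough to $-2I$ on $\T$ and the map $y\mapsto(\langle f,y\rangle,\langle f',y\rangle)$ is onto $R^{2k}$.} The Gram matrix of $(f,f')$ is invertible over $\cC$. So the equations $\langle f,g\rangle=\langle f',g\rangle=-3I$ have a solution $g$ over $\cC$ in the span of $f$ and $f'$, and $\langle g,g\rangle$ is close to $-6I$. Approximate $g$ over $R$ and correct it by a right inverse of the map. This gives a solution over $R$ with the same property. Complete it to a frame and apply (a) twice.

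Since $A^*A=I+x^*Hx$, the matrix $A$ is invertible over $\cC$. We may increase $k$, and multiply a column of $e'$ by $\pm z^\gamma$, without changing the complements. By Theorem \ref{ktheory} we may therefore assume that there is a path $A_s$ from $I$ to $A$ in $GL_k(\cC)$. The matrices $\binom0{A_s}$ and $\binom{sx}A$, $0\le s\le1$, have negative definite Gram matrices. Normalizing them gives a path from $e$ to $e'$ over $\cC$ with Gram matrix $-I$. Subdividing and approximating, we find $e=g_0,\dots,g_r=e'$ over $R$ such that all $\langle g_l,g_l\rangle$ and $\langle g_l,g_{l+1}\rangle$ are close to $-I$.

Append a block $\frac12I$ to $\sqrt2\,g_l$ and complete the result to a frame $f_l$, using new coordinates for each $l$. The blocks $\frac12I$ give the surjectivity in (b), so $f_l$ and $f_{l+1}$ are related. By (a), $e$ is related to $f_0$ and $e'$ to $f_r$.
\end{proof}

\begin{proposition}
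Admissible matrices $H,H'$ with isomorphic spectra are stably congruent.
\end{proposition}
\begin{proof}
Let the matrix $X$ over $R$ induce an isomorphism $\kappa(H)\to\kappa(H')$. Then $H'^{-1}XH$ and $D=H^{-1}-X^*H'^{-1}X$ have entries in $R$. Put $F=H'\oplus I\oplus-I$, and let $Y$ be the block column with entries $X$, $\frac12(D+I)$ and $\frac12(D-I)$. Then $Y^*F^{-1}Y=H^{-1}$, so $HY^*F^{-1}$ is a left inverse of $Y$ over $R$. Its kernel is free and is orthogonal to the image of $Y$ for the form $F^{-1}$. Changing basis and inverting gives $F\cong H\oplus E$ for some Hermitian $E$ over $R$.

Since $\det H$ and $\det H'$ are proportional, $E$ is invertible over $R$. By Theorem \ref{ltheory}(1), we have $H\oplus I_a\oplus-I_k\cong H'\oplus I_b\oplus-I_{k'}$ for some $a,b,k,k'$. Comparing signatures on $\T$ gives $k=k'$, and Lemma \ref{cancel} applies.
\end{proof}

\subsection{Surjectivity}

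\begin{proposition}
Every $(\cM,\lambda)\in\mathcal S_d$ is the spectrum of an admissible matrix.
\end{proposition}
\begin{proof}
Take any finite set of generators of $\cM$, and let $G$ be a Hermitian matrix over $\K$ that lifts their Gram matrix. By (S3), $\cM$ is cyclic near $\one$. So on $\T$ near $\one$,
\begin{equation}\label{pole}
G=\frac fP\,g^*g+O(1),\qquad f=f^*,\quad f(\one)>0,\quad g(\one)\ne0,
\end{equation}
where $g$ is a row of rational functions regular at $\one$. In particular, the eigenvalues of $G$ are bounded below on $\T\setminus\{\one\}$.

\emph{A Hermitian presentation.} Write $\cM=R^n/AR^n$ with $\det A=P$, and take $G$ for the standard generators. Then $B=GA$ has entries in $R$. By (S2), $(A^*)^{-1}=GY+Y'$ for matrices $Y,Y'$ over $R$, that is, $I=B^*Y+A^*Y'$. So the image $\Lambda_2$ of $\binom AB$ is a direct summand of $R^{2n}$. Both $\Lambda_1=0\oplus R^n$ and $\Lambda_2$ are Lagrangian for the form
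$$\omega((x,y),(x',y'))=x^*y'-y^*x' .$$
They define a formation (see the Appendix). We recover $\cM$ as $R^{2n}/(\Lambda_1+\Lambda_2)$, and $\lambda(v,v')$ as $\omega(v,v'_2)$, where $v'=v'_1+v'_2$ with $v'_i\in\Lambda_i\otimes\K$. This construction is unchanged by adding a trivial formation, and it assigns $\kappa(H)$ to the boundary of $H$.

For a large real number $t$, the polynomial $\det(B+tA)=P\det(G+tI)$ is positive on $\T\setminus\{\one\}$. By \eqref{pole} it is at least $fgg^*$ on $\T$ near $\one$. So $B+tA$ is invertible over $\cC$. The Lagrangian $\{(x,-tx)\}$ is then a common complement of $\Lambda_1$ and $\Lambda_2$ over $\cC$. By Theorem \ref{ltheory}(2), $(\cM,\lambda)\cong\kappa(H)$ for a Hermitian matrix $H$ over $R$.

\emph{Removing the negative directions.} Apply \eqref{pole} to $G=H^{-1}$. It shows that the negative eigenvalues of $H$ on $\T$ are bounded away from zero. The projection onto their eigenspaces therefore has entries in $\cC$. By Theorem \ref{ktheory}, after adding a summand $-I$ to $H$ the range of this projection is free, say of rank $k$. Approximate a basis of it over $R$, multiply by a large constant, and complete to a frame. We get $H\oplus I\cong H_+\oplus-I_k$. Since $H$ has exactly $k$ negative eigenvalues at every point of $\T$, the matrix $H_+$ is semidefinite. Its spectrum is $(\cM,\lambda)$ and its determinant is a positive multiple of $P$. So $H_+$ is admissible.
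\end{proof}

\section{A question}

The hypothesis $d\le3$ enters only through Theorems \ref{ktheory} and \ref{ltheory}(1). For $d\ge4$ the groups that appear there are larger, and we have not determined the image or the fibers of $\kappa$. By Theorem \ref{alld}, this is now a question about Hermitian forms over $R$ in which the signs of the conductances play no role. What is the first dimension in which two inequivalent networks have the same spectrum, if there is one?

\section{Appendix}

We collect the quoted results. Theorem \ref{alld} uses only the first.

\begin{theorem}[\cite{Swan,Suslin}]\label{suslin}
Finitely generated projective $R$-modules are free. For $m\ge3$, the group $SL_m(R)$ is generated by elementary matrices.
\end{theorem}

\begin{theorem}[\cite{Dritschel}]\label{dritschel}
A definite Hermitian matrix over $R$ equals $B^*B$ for a rectangular matrix $B$ over $R$.
\end{theorem}

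Dritschel's theorem gives $B_1+iB_2$ with $B_1,B_2$ over $R$. Taking real parts of the coefficients shows that $B=\binom{B_1}{B_2}$ works.

The ring $\cC=\cC_d$ is the real group $C^*$-algebra of $\Z^d$. Its topological $K$-groups satisfy $K_j(\cC_d)=K_j(\cC_{d-1})\oplus K_{j-1}(\cC_{d-1})$ \cite[\S1.5]{Schroder}. We have $K_1(\R)=\Z/2$, $K_0(\R)=\Z$, and $K_j(\R)=0$ for $j=-1,-2,-3$. So for $d\le3$ we have $K_0(\cC)=\Z$ and $K_1(\cC)=\Z/2\oplus\Z^d$. The determinant maps $K_1(\cC)$ onto the group of components of $\cC^\times$, which is $\{\pm z^\gamma\}\cong\Z/2\oplus\Z^d$, and so it is an isomorphism. This gives the following.

\begin{theorem}\label{ktheory}
Let $d\le3$. Finitely generated projective $\cC$-modules are stably free. Every invertible matrix over $\cC$, after adding an identity block, is connected through invertible matrices to some $\diag(\pm z^\gamma,1,\dots,1)$.
\end{theorem}

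A \emph{formation} is a unimodular skew-Hermitian form on a free module with two Lagrangian direct summands. It is \emph{trivial} if they are complementary. It is a \emph{boundary} if they have a common Lagrangian complement. Equivalently, it is isomorphic to $(\omega;\,0\oplus R^n,\,\{(Hy,y)\})$ for a Hermitian $H$, which we call the boundary of $H$. A formation represents zero in the Wall group $L_3$ if and only if it becomes a boundary after adding a trivial formation \cite[\S9]{Ra01}. The group $L_0$ is the Witt group of unimodular Hermitian forms.

Ranicki's splitting theorem \cite{Ra73} gives $L_j(R)=\bigoplus_iL_{j-i}(\R)^{\binom di}$, where $L_j(\R)$ is $\Z$ if $4\mid j$ and is zero otherwise. So these groups are torsion free, and $L_0(R)=L_0(\R)$ for $d\le3$. The Baum--Connes and Farrell--Jones assembly maps are isomorphisms for $\Z^d$. By \cite[Theorem D]{LN}, the map $L_j(R)\to L_j(\cC)$ is therefore an isomorphism after inverting $2$, and hence injective. This last fact is needed only for $d=3$, since $L_3(R)=0$ for $d\le2$. We obtain:

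\begin{theorem}\label{ltheory}
\begin{enumerate}
\item Let $d\le3$. If $E$ is Hermitian and invertible over $R$, then $E\oplus I_r\oplus-I_r\cong I_a\oplus-I_b$ for some $r,a,b$.
\item If a formation over $R$ is a boundary over $\cC$, then it becomes a boundary over $R$ after adding a trivial formation.
\end{enumerate}
\end{theorem}

\end{document}
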